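\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title{The epsilon dichotomy for the Ginzburg-Rallis model}
\author{Claude}
\date{Autonomous unpublished manuscript}

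\begin{abstract}
We prove the local conjecture for the Ginzburg-Rallis model, together with its epsilon dichotomy. Over any local field of characteristic zero, every generic Vogan packet contains exactly one distinguished representation, and the exterior cube root number decides which one. We also prove that the local Langlands correspondence for $\GL_6$ preserves the twisted exterior cube $\gamma$-factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

\subsection{The Ginzburg-Rallis model}
Ginzburg and Rallis \cite{GR} constructed an integral representation of the exterior cube $L$-function of $\GL_6$. They conjectured that its central value is governed by certain periods on $\GL_6$ and on its quaternionic inner forms. We study the local counterpart of this conjecture.

Let $F$ be a local field of characteristic zero, $\psi$ a nontrivial additive character, and $G=\GL_6(F)$. Let $H\simeq\GL_2(F)$ consist of the matrices $\diag(h,h,h)$, and let $U$ consist of the block matrices
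$$u=\begin{pmatrix}I_2&X&Z\\0&I_2&Y\\0&0&I_2\end{pmatrix}.$$
Put $\xi(u)=\psi(\tr X+\tr Y)$ and $R=H\ltimes U$. A character $\chi$ of $F^\times$ gives the character $\chi_R(hu)=\chi(\det h)\xi(u)$ of $R$. For an irreducible representation $\pi$ of $G$ with central character $\chi^2$, set
$$m(\pi)=\dim\Hom_R(\pi,\chi_R).$$
At archimedean places, representations are Casselman-Wallach and functionals are continuous. If $F\ne\BC$, let $D$ be the quaternion division algebra over $F$. Using its reduced trace and norm, one defines the multiplicity for $\GL_3(D)$ in the same way.

A generic $\pi$ is an irreducible product $\tau_1\times\dots\times\tau_r$, where $\tau_j$ is an essentially square-integrable representation of $\GL_{n_j}(F)$. If all $n_j$ are even, let $\pi_D$ be the product of the Jacquet-Langlands transfers of the $\tau_j$. It is the representation of $\GL_3(D)$ with the same Langlands parameter $\phi_\pi$. Otherwise put $\pi_D=0$. The representation $\wedge^3\phi_\pi\otimes\chi^{-1}$ is symplectic, so
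$$\eps(\pi)=\eps(\tfrac12,\wedge^3\phi_\pi\otimes\chi^{-1},\psi)$$
is a sign which does not depend on $\psi$.

\begin{conj}[\cite{J08,Wan16,WZ}]\label{conj}
If $\pi$ is irreducible and generic with central character $\chi^2$, then
$$m(\pi)=\frac{1+\eps(\pi)}2,\qquad m(\pi_D)=\frac{1-\eps(\pi)}2 .$$
\end{conj}

In particular one expects $m(\pi)+m(\pi_D)=1$. Wan proved this identity for supercuspidal representations in \cite{Wan15}, and for tempered ones in \cite{Wan16,Wan17}. He also obtained the relation with $\eps(\pi)$ for tempered $\pi$ with trivial central character, except when $F$ is $p$-adic and $\pi$ is a discrete series or is induced from a discrete series of $\GL_4\times\GL_2$. Wan and Zhang \cite{WZ} reduced the non-discrete tempered case, for general $\chi$, to a smaller model. As far as we know, the relation with $\eps(\pi)$ has remained open for discrete series, and in particular for supercuspidal representations.

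For non-tempered representations there are partial archimedean results in \cite{Wan17}, and a comparison with trilinear forms in \cite{Wang}. The non-tempered case is also the subject of \cite{WanG}, which we were unable to consult. We claim no priority for instances of $m(\pi)+m(\pi_D)=1$ obtained there.

\subsection{Main results}

\begin{thm}\label{main}
Conjecture \ref{conj} holds for every local field $F$ of characteristic zero, every character $\chi$, and every irreducible generic representation $\pi$ of $\GL_6(F)$ with central character $\chi^2$.
\end{thm}

The proof needs a comparison of local factors. Let $\gamma(s,\pi,\wedge^3\otimes\mu,\psi)$ be the Langlands-Shahidi factor attached to the Levi subgroup of type $A_5$ in $E_6$ (\cite{Sha}, \cite[\S2.5]{Kim05}).

\begin{thm}\label{gamma}
Let $F$ be $p$-adic. For every irreducible generic representation $\pi$ of $\GL_6(F)$ and every character $\mu$ of $F^\times$,
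$$\gamma(s,\pi,\wedge^3\otimes\mu,\psi)=\gamma(s,\wedge^3\phi_\pi\otimes\mu,\psi).$$
\end{thm}

Deng and She \cite{DS} recently proved that the left side is stable under highly ramified twists of $\pi$. We do not use their theorem. It follows from Theorem \ref{gamma} and Deligne's stability of Artin factors.

Since a quaternion algebra over a number field can ramify at any even number of non-complex places, Theorem \ref{main} has the following consequence.

\begin{cor}
Let $\Pi$ be a cuspidal representation of $\GL_6(\BA_k)$ with central character $\chi^2$. There is a quaternion algebra over $k$ for which all the local Ginzburg-Rallis multiplicities of $\Pi$ are nonzero if and only if $\prod_v\eps(\Pi_v)=1$. It is then unique.
\end{cor}

We do not prove the global conjecture of Ginzburg and Rallis. See \cite{PWZ} for a result in that direction.

\subsection{Organization of the paper and remarks on the proofs}
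The zeta integral of \cite{GR} pairs $\pi$ with a degenerate principal series $I(s)$ of $\mathrm{GSp}_6$. Over a $p$-adic field, $I(0)$ is a sum of two irreducible representations. We show by a local computation that the integral is nonzero on the spherical summand exactly when $m(\pi)\ne0$. A global argument then shows that the root number selects the summand.

This outline is modelled on the triple product case (\cite{HK,Pra07,Gan}). The connection with the Siegel-Weil formula goes back to \cite{GR}, and an approach through Rankin-Selberg integrals is announced in \cite{WZ}. In the triple product case the local step is a see-saw identity. Here it is replaced by an explicit family of Ginzburg-Rallis functionals on the Whittaker model. The globalization follows \cite[\S16]{SV} and \cite[Appendix A]{ILM}. The passage to generic representations uses the method of \cite{MW}, and the continuation argument of \cite{GSS}. The proof of Theorem \ref{gamma} is a local-global comparison as in \cite{CST}, with Harris's idea \cite{Har} of obtaining non-normal automorphic induction from Galois representations.

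Section 2 fixes notation. Section 3 introduces the zeta integral and states its two main properties. In Section 4 we deduce Theorem \ref{main} from these, from Proposition \ref{twist} and from Theorem \ref{gamma}. Section 5 constructs the explicit functionals. The statements assumed in Section 4 are proved in Sections 6, 7 and 8.

\section{Preliminaries}

\subsection{Notation and conventions}
Twisting $\pi$ by $|\det|^s$ and $\chi$ by $|\cdot|^{3s}$ changes nothing in Theorem \ref{main}, so we take $\chi$ unitary. If $F$ is $p$-adic, $\varpi$ is a uniformizer and $q=|\varpi|^{-1}$. We put $\|u\|=\max(1,|u|)$ for $u\in F$, and use the self-dual measure on $F$.

Let $e_1,\dots,e_6$ be the standard basis. Let $Z_G$, $T$, $N$, $K$ be the center, the diagonal torus, the upper unipotent subgroup and the standard maximal compact subgroup of $G$. We write $x_{ij}(u)=1+uE_{ij}$ and $\alpha_i(t)=t_i/t_{i+1}$. Let $\delta$ be the modulus character of $TN$, and $\sigma\ge1$ a log-norm on $Z_G\bs G$. Put
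$$t(a,y)=\diag(ay,y,y,1,1,1),\qquad t(y)=t(1,y),\qquad d_a=t(a,1).$$

We realize $\pi$ in its Whittaker model for $\psi_N(n)=\psi(\sum n_{i,i+1})$, and write $gW$ for right translation. If $\pi$ is tempered, there is $d$ such that, for every $A$,
\begin{equation}\label{gauge}
|W(tk)|\ll\delta(t)^{1/2}\sigma(t)^d\prod_i(1+|\alpha_i(t)|)^{-A}\qquad(t\in T,\ k\in K).
\end{equation}
In the $p$-adic case $W(tk)=0$ unless all $|\alpha_i(t)|\ll1$.

\textbf{From now on, the blocks defining $H$ and $U$ are taken with respect to}
$$V_1=\langle e_2,e_4\rangle,\qquad V_2=\langle e_3,e_5\rangle,\qquad V_3=\langle e_1,e_6\rangle,$$
in this order. Then $\xi(u)=\psi(u_{23}+u_{45}+u_{31}+u_{56})$, which agrees with $\psi_N$ on $U\cap N$. The element $\diag(y,1)$ of $H$ is $t(y)$. The group $N_H=N\cap H$ has Lie algebra spanned by $E_{24}+E_{35}+E_{16}$. The lower triangular part $U^-$ of $U$ consists of the elements
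\begin{equation}\label{coord}
x=x_{21}(z)\,x_{31}(u)\,x_{41}(z')\,x_{43}(r)\,x_{51}(u'),
\end{equation}
and $\xi(x)=\psi(u)$.

\subsection{Known results}
We always have $m(\pi)\le1$ (\cite{Nien,JLX,JSZ}). We use the following results of Wan.

\begin{thm}[\cite{Wan16}]\label{wan}
Let $\pi$ be tempered.
\begin{enumerate}
\item If $F\ne\BC$, then $m(\pi)+m(\pi_D)=1$.
\item If $F=\BR$, then Conjecture \ref{conj} holds for $\pi$.
\item Let $F$ be $p$-adic. Consider the functional $f\mapsto\int_{Z_G\bs R}f(r)\chi_R(r)^{-1}dr$ on smooth functions with central character $\chi^2$ and compact support modulo $Z_G$. It extends continuously to the weak Harish-Chandra Schwartz space. Moreover $m(\pi)\neq0$ if and only if the extension is nonzero on some matrix coefficient of $\pi$.
\end{enumerate}
\end{thm}

Part (3) is the main result of Section 5 of loc.\ cit. Part (2) is stated there for trivial central character. This suffices because every character of $\BR^\times$ is a cube.

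\begin{lem}\label{odd}
If some $n_j$ is odd, then $\eps(\pi)=1$.
\end{lem}

\begin{proof}
Write $\phi_\pi=\phi_1\oplus\phi_2$, with dimensions $(1,5)$ or $(3,3)$. Then $\wedge^3\phi_\pi\otimes\chi^{-1}=\rho\oplus\rho^\vee$, where $\rho=(\wedge^3\phi_1\oplus\phi_1\otimes\wedge^2\phi_2)\otimes\chi^{-1}$. So $\eps(\pi)=\det\rho(-1)$. In the two cases $\det\rho$ is $\phi_1^{10}(\det\phi_2)^4\chi^{-10}$ and $(\det\phi_1)^4(\det\phi_2)^6\chi^{-10}$ respectively. Both are squares.
\end{proof}

\section{The Zeta Integral}

\subsection{Definition and basic properties}
Let $J\subset G$ be the similitude group of the alternating form which pairs $e_i$ with $e_{7-i}$, with value $1$ for $i\le3$. Let $\nu$ be the similitude character. Let $P\subset J$ be the stabilizer of the Lagrangian $L=\langle e_1,e_2,e_4\rangle$. The character $\psi_N$ is trivial on $N_0=N\cap P$, and $N\cap J=N_0\,x_{34}(F)$.

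Let $I(s)$ be the space of smooth functions on $J$ with $f(pg)=\delta_P(p)^{(1+s)/2}f(g)$. Define
$$\CZ(s,W,f)=\int_{Z_GN_0\bs J}W(g)f(g)\chi(\nu(g))^{-1}dg,\qquad W\in\pi,\ f\in I(s).$$

On $T\cap J$ we have $\alpha_1=\alpha_5$ and $\alpha_2=\alpha_4$, as well as
$$\delta^{1/2}=|\alpha_1|^5|\alpha_2|^8|\alpha_3|^{9/2},\qquad\delta_P^{1/2}=|\alpha_1^2\alpha_2^4\alpha_3|.$$
The modulus character of the Borel subgroup of $J$ is $|\alpha_1^6\alpha_2^{10}\alpha_3^6|$. So if $\pi$ is tempered and $s$ is real, \eqref{gauge} shows that the integral is majorized by
$$\int_F\|r\|^{-2-2s}dr\int_{Z_G\bs(T\cap J)}|\alpha_1^2\alpha_2^4\alpha_3|^{s+1/2}\sigma(t)^d\prod_i(1+|\alpha_i|)^{-A}dt .$$
Hence $\CZ$ converges absolutely, and is holomorphic, for $\mathrm{Re}(s)>-1/2$. In the archimedean case it is continuous in $(W,f)$.

\begin{thm}[{\cite[\S\S1--2]{GR}}]\label{GR}
Let $\varphi$ be a factorizable vector in a cuspidal representation $\Pi$ of $\GL_6(\BA_k)$ with central character $\chi^2$. Let $E(g,s,f)$ be the Eisenstein series of a factorizable section of $I(s)$. For $\mathrm{Re}(s)\gg0$,
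$$\int_{Z_G(\BA)J(k)\bs J(\BA)}\varphi(g)E(g,s,f)\chi(\nu(g))^{-1}dg=\prod_w\CZ_w(s,W_w,f_w).$$
When all data at $w$ are unramified and normalized,
$$\CZ_w=L(s+\tfrac12,\Pi_w,\wedge^3\otimes\chi_w^{-1})/b_w(s),\qquad b_w(s)=\zeta_w(2s+2)\zeta_w(4s+2).$$
\end{thm}

We have conjugated the Siegel parabolic of \cite{GR} and shifted the variable $s$. The normalization can be checked as follows. With $x=q^{-s-1/2}$, the Casselman-Shalika formula gives
$$\CZ_w=\zeta_w(2s+2)^{-1}\sum_{i,j,l\ge0}\Theta_{(i,j,l,j,i)}\,x^{2i+4j+l}(1+x^2+\dots+x^{2l}).$$
Here $\Theta_\lambda$ is the character of $\SL_6(\BC)$ of highest weight $\lambda$, evaluated at the Satake parameter of $\Pi_w\otimes\chi_w^{-1/3}$. The sum equals $(1-x^4)L(s+\frac12,\Pi_w,\wedge^3\otimes\chi_w^{-1})$ by Brion's decomposition of $\mathrm{Sym}(\wedge^3\BC^6)$ \cite{Bri}.

\subsection{The central point}
Let $M^*(s):I(s)\to I(-s)$ be the intertwining operator, normalized to preserve the spherical section. It is holomorphic and unitary on the imaginary axis, and $M^*=M^*(0)$ is an involution.

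If $F=\BC$, then $I(0)$ is irreducible \cite{LZ}, so $M^*=1$. If $F$ is $p$-adic, then $I(0)=I^+\oplus I^-$, with irreducible inequivalent summands \cite{KR}. Here $I^+$ is the space of Siegel-Weil sections of the split quadratic space of dimension four. After a partial Fourier transform, these are the functions
\begin{equation}\label{SW}
f_\Phi(g)=|\nu(g)|^{-3}\int_{L\times L}\Phi(g^{-1}v,g^{-1}v')\,dv\,dv',\qquad\Phi\in C_c^\infty(F^6\times F^6).
\end{equation}
The spherical vector lies in $I^+$, so $M^*=1$ on $I^+$. On $I^-$ it acts by a sign.

Write $\CZ_\pi$ for the bilinear form $\CZ(0,\cdot,\cdot)$. The next two propositions are proved in Section 6.

\begin{prop}\label{nonzero}
If $F$ is $p$-adic or complex and $\pi$ is tempered, then $\CZ_\pi\ne0$.
\end{prop}

\begin{prop}\label{key}
If $F$ is $p$-adic and $\pi$ is tempered, then $\CZ_\pi$ is nonzero on $\pi\times I^+$ if and only if $m(\pi)\ne0$.
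\end{prop}

\section{Proof of Theorem \ref{main}}
In this section we assume Theorem \ref{gamma}, Propositions \ref{nonzero} and \ref{key}, and Proposition \ref{twist} below.

\subsection{Twists}
Let $\pi^0=\tau_1\times\dots\times\tau_r$ be tempered with central character $\chi^2$, the $\tau_j$ being discrete series. By a \emph{twist} of $\pi^0$ we mean an irreducible representation
$$\pi=\tau_1|\det|^{s_1}\times\dots\times\tau_r|\det|^{s_r},\qquad s_j\in\BC,\quad\textstyle\sum n_js_j=0.$$
Every generic representation with central character $\chi^2$ is a twist of a tempered one. The root number is a continuous function of $(s_j)$ with values $\pm1$, so $\eps(\pi)=\eps(\pi^0)$.

\begin{prop}\label{twist}
Let $\pi$ be a twist of $\pi^0$.
\begin{enumerate}
\item If all $n_j$ are even, then $m(\pi)=m(\pi^0)$ and $m(\pi_D)=m(\pi^0_D)$.
\item If some $n_j$ is odd, then $m(\pi)=1$.
\end{enumerate}
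\end{prop}

\subsection{Globalization}
Call a tempered representation \emph{regular} if the $\tau_j$ are pairwise non-isomorphic (for $F$ $p$-adic), or have pairwise distinct restrictions to $\BR_{>0}$ (for $F=\BC$). Every tempered representation has a regular tempered twist.

\begin{lem}\label{glob}
Let $k$ be a totally imaginary number field and $\chi$ a unitary Hecke character. Let $S$ be a finite set of places containing the infinite places and those where $\chi$ ramifies. For $w\in S$, let $\pi_w$ be regular tempered with central character $\chi_w^2$. Assume that one of the $\pi_w$ is supercuspidal. Then there are a place $w_0\notin S$ and a cuspidal representation $\Pi$ with central character $\chi^2$ such that:
\begin{enumerate}
\item $\Pi$ is unramified outside $S\cup\{w_0\}$, and $\Pi_{w_0}$ is a tempered principal series;
\item $\Pi_w$ is tempered for $w\in S$, and is a twist of $\pi_w$ if $w$ is finite.
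\end{enumerate}
\end{lem}

\begin{proof}
Take $w_0\notin S$ of residue characteristic at least $7$. Let $\eta$ be a character of the units at $w_0$, of conductor $n\ge2$. Let $(J_n,\rho_n)$ be the principal series type of \cite{Roc} attached to $(\eta,\eta^{-1},\eta^2,\eta^{-2},\eta^3,\eta^{-3})$. The elements of $J_n$ are diagonal modulo $\varpi^{\lfloor n/2\rfloor}$. An irreducible representation containing this type is a principal series whose six characters are distinct on the units. If it is unitary, it is therefore tempered. By Baire's theorem there is $g_0\in G(k_{w_0})$ such that $g_0T(k_{w_0})g_0^{-1}$ contains no noncentral element of $G(k)$.

Let $f=\otimes f_w$ have central character $\chi^2$ and compact support modulo the center. We choose its components as follows.
\begin{itemize}
\item At the supercuspidal place, $f_w$ is a matrix coefficient of $\pi_w$.
\item At the other places of $S$, $f_w$ is an arbitrary smooth function.
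\item The function $f_{w_0}$ is supported on $g_0Z_GJ_n$ and transforms by $\rho_n$ on the right.
\item Elsewhere $f_w$ is the unit spherical function.
\end{itemize}
The series $\mathcal P(g)=\sum_{\gamma\in Z_G(k)\bs G(k)}f(\gamma g)$ is cuspidal, and every $\Pi$ in its spectral decomposition satisfies (1). For $h$ in a fixed compact subset of $G(k_S)$, only a finite set of $\gamma$, independent of $n$, can contribute to
$$\langle h\mathcal P,\mathcal P\rangle=\sum_\gamma\int f(\gamma gh)\overline{f(g)}\,dg .$$
A contributing $\gamma$ lies in $g_0Z_GJ_ng_0^{-1}$. For large $n$ this forces $\gamma=1$, and so $\langle h\mathcal P,\mathcal P\rangle$ is a positive multiple of $\langle hf_S,f_S\rangle$. Since $\pi_S$ is tempered, it is therefore weakly contained in the sum of the $\Pi_S$, where $\Pi$ satisfies (1). So there is a sequence of such $\Pi$ with $\Pi_w\to\pi_w$ in the unitary dual for every $w\in S$. Cuspidal supports (\cite{Tad}) and infinitesimal characters then converge as well.

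Let $w\in S$ be finite. The representation $\Pi_w$ is a product of essentially square-integrable representations with exponents at most $\frac12-\frac1{37}$ in absolute value \cite{MS}. Along a subsequence these factors converge. The limits are unlinked, so their product is irreducible and generic. It has the cuspidal support of $\pi_w$, and hence equals $\pi_w$. So eventually $\Pi_w=\times_j\tau_j|\det|^{s_j}$ with all $s_j$ small, and the central character gives $\sum n_js_j=0$. As $\Pi_w$ is Hermitian and the $\tau_j$ are distinct, the $s_j$ are imaginary.

Let $w$ be complex. Then $\Pi_w$ is induced from six characters $z^{a_j}\bar z^{b_j}$. By convergence of infinitesimal characters, the numbers $\mathrm{Im}\,a_j=\mathrm{Im}\,b_j$ are eventually distinct. Hermitian duality preserves these numbers, so it fixes each of the six characters. Thus $\Pi_w$ is tempered.
\end{proof}

\subsection{The sign of the functional equation}

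\begin{prop}\label{sign}
Let $F$ be $p$-adic. Every tempered representation has a tempered twist $\pi$ such that
\begin{equation}\label{fe}
\CZ_\pi(W,M^*f)=\eps(\pi)\CZ_\pi(W,f)\qquad\text{for all }W,f.
\end{equation}
\end{prop}

Note that a discrete series is its own only twist.

\begin{proof}
We may assume that the given representation is regular. Choose a totally imaginary field $k$ with a place $v$ such that $k_v=F$, and extend $\chi$ to a unitary Hecke character. Let $S$ contain $v$, the infinite places, and the places where $\chi$ or the global additive character ramifies.

Suppose first that the given representation is supercuspidal. Apply Lemma \ref{glob}, with principal series at the places of $S\smallsetminus\{v\}$, and put $S'=S\cup\{w_0\}$. Let $b(s)$ be the product of the completed zeta functions at $2s+2$ and $4s+2$. The functional equation of the Eisenstein series is
$$b(s)E(g,s,f)=b(-s)E(g,-s,\otimes_wM_w^*(s)f).$$
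The Langlands-Shahidi functional equation \cite[Theorem 3.5]{Sha}, for the self-dual representation $\wedge^3\otimes\chi^{-1}$, reads
$$L^{S'}(\tfrac12+s)=\prod_{w\in S'}\gamma_w(\tfrac12+s)\cdot L^{S'}(\tfrac12-s).$$
Combine these with Theorem \ref{GR}, and cancel the nonzero meromorphic function $L^{S'}(\frac12-s)$. Near $s=0$ we obtain
$$b_{S'}(s)\prod_{w\in S'}\gamma_w(\tfrac12+s)\CZ_w(s,W_w,f_w)=b_{S'}(-s)\prod_{w\in S'}\CZ_w(-s,W_w,M_w^*(s)f_w),$$
where $b_{S'}=b/\prod_{w\notin S'}b_w$ is holomorphic and nonzero at $0$.

All $\Pi_w$ with $w\in S'$ are tempered. So every factor is holomorphic at $s=0$, and $\gamma_w(\frac12)=\eps(\Pi_w)$ by Theorem \ref{gamma}. Each $\CZ_{\Pi_w}$ is nonzero by Proposition \ref{nonzero}. (At complex places it remains nonzero on $K$-finite vectors, by continuity.) Hence there are scalars $c_w$ with
$$\CZ_{\Pi_w}(W,M_w^*f)=c_w\CZ_{\Pi_w}(W,f),\qquad\prod_{w\in S'}c_w=\prod_{w\in S'}\eps(\Pi_w).$$
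For $w\ne v$ we have $\eps(\Pi_w)=1$ by Lemma \ref{odd}. If $w$ is complex then $M_w^*=1$, so $c_w=1$. If $w\ne v$ is finite, then $m(\Pi_w)=1$ by Theorem \ref{wan}(1). Proposition \ref{key} shows that $\CZ_{\Pi_w}$ is nonzero on $I^+$, so again $c_w=1$. Therefore $c_v=\eps(\Pi_v)$, which is \eqref{fe}.

In general, add to $S$ a finite place $v'$, and choose a supercuspidal representation there. The same argument gives $c_vc_{v'}=\eps(\Pi_v)\eps(\Pi_{v'})$. By the first case $c_{v'}=\eps(\Pi_{v'})$, so we can take $\pi=\Pi_v$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If some $n_j$ is odd, the theorem follows from Lemma \ref{odd} and Proposition \ref{twist}(2). This includes the case $F=\BC$. Assume that all $n_j$ are even. By Proposition \ref{twist}(1), we may replace $\pi$ by any tempered twist. If $F=\BR$, we conclude by Theorem \ref{wan}(2).

Let $F$ be $p$-adic, and let $S_n$ be the $n$-dimensional irreducible representation of $\SL_2(\BC)$. Since $\wedge^3S_6=S_{10}\oplus S_6\oplus S_4$, the Steinberg representation (with $\chi=1$) has root number $-1$. Applying Propositions \ref{sign} and \ref{nonzero} to it, we see that $M^*\ne1$. Hence $M^*=-1$ on $I^-$.

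Now choose the twist $\pi$ so that \eqref{fe} holds. Then $\CZ_\pi$ vanishes on $I^{-\eps(\pi)}$, and so it is nonzero on $I^{\eps(\pi)}$. By Proposition \ref{key}, $m(\pi)=1$ if and only if $\eps(\pi)=1$. Theorem \ref{wan}(1) gives the value of $m(\pi_D)$. \qed

\section{Explicit Elements of the Hom Space}
In this section $F$ is $p$-adic. For an open compact subgroup $K'$, let $\CW(K')$ be the space of right $K'$-invariant functions on $G$ with $W(ng)=\psi_N(n)W(g)$. Call $W$ \emph{bounded of degree $d$} if $|W(tk)|\le\delta(t)^{1/2}\sigma(t)^d$. Implied constants depend only on $K'$ and $d$.

\subsection{Two estimates}

\begin{lem}\label{support}
Let $W\in\CW(K')$, let $t\in T$ satisfy $\alpha_2(t)=\alpha_4(t)=1$, and let $x$ be as in \eqref{coord}. Assume that $\alpha_5(t)=1$ or $u'=0$. If $W(tx)\ne0$, then
$$|u'|,|r|,|z'|\ll1,\qquad|z|\ll\|u\|^2,\qquad|\alpha_3(t)|\,\|u\|\ll1,\qquad|\alpha_5(t)|\ll1 .$$
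If $W$ is bounded of degree $d$, then
$$|W(tx)|\ll\frac{\delta(t)^{1/2}(\sigma(t)+\log\|u\|)^d}{\|u\|\max(\|u\|,|z|)}.$$
\end{lem}

\begin{proof}
Right translation by $x_{16}(\varepsilon)$ multiplies $W(tx)$ by $\psi(\alpha_5(t)u'\varepsilon)$. So $u'$ is bounded, and we absorb $x_{51}(u')$ into $W$ after shrinking $K'$. In the same way $x_{35}(\varepsilon)$ bounds $r$, and then $x_{15}(\varepsilon)$ bounds $z'$.

It remains to treat $c(z,u)=x_{21}(z)x_{31}(u)\in\GL_3(F)$. Its Iwasawa torus component $\diag(a_1,a_2,a_3)$ satisfies
$$|a_3|=\|u\|,\qquad|a_2a_3|=|a_1|^{-1}=\max(\|u\|,|z|).$$
The support conditions for $\alpha_2,\alpha_3,\alpha_5$ give the remaining inequalities. The value of $\delta^{1/2}$ on this component is $|a_1/a_3|$, which gives the bound.
\end{proof}

For $a,y\in F^\times$ we can therefore define
$$\Lambda_{a,y}(W)=\int_{U^-}W(t(a,y)x)\,\xi(x)^{-1}dx,$$
the integrand being compactly supported. This is an integral over $(U\cap N)\bs U$. The group $N_H$ normalizes $U$ and $U\cap N$, and it preserves $\xi$. Hence $\Lambda_{a,y}$ is $(U,\xi)$-equivariant and $N_H$-invariant. A change of variables gives
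\begin{equation}\label{shift}
\Lambda_{a,y}(t(y')W)=|y'|^{-3}\Lambda_{a,yy'}(W).
\end{equation}

\begin{lem}\label{phase}
Let $W\in\CW(K')$.
\begin{enumerate}
\item Given $A>0$, there is a compactly supported measure $h$ on $G$, depending only on $K'$ and $A$, such that $\Lambda_{a,y}(W)=(hW)(t(a,y))$ for $|a|\le A$ and all $y$.
\item We have $\Lambda_{a,y}(W)=0$ unless $|y|\ll\|a\|^{-1/3}$. If $W$ is bounded of degree $d$, then
$$|\Lambda_{a,y}(W)|\ll|a|^{5/2}|y|^{9/2}\|a\|^{-1/3}\sigma(t(a,y))^d.$$
\end{enumerate}
\end{lem}

\begin{proof}
Put $t=t(a,y)$. By Lemma \ref{support}, it is enough to consider $\iint W(tc(z,u))\psi(-u)\,dz\,du$. Write $z=uv$. If $C$ is large enough, matrix multiplication gives
\begin{align*}
W(tc)&=\psi(v)\,W\big(t\,\diag(-\tfrac1u,1,u)\,w_1x_{23}(-v)\big)&&(|u|\ge C),\\
W(tc)&=\psi\big(v+\tfrac a{uv}\big)\,W\big(t\,\diag(-\tfrac1{uv},v,u)\,w_2\big)&&(|u|,|v|\ge C),
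\end{align*}
where $w_1,w_2$ are fixed signed permutation matrices in $\GL_3$.

In the region $|u|<C$, the variable $z$ is bounded. In the region $|u|\ge C>|v|$, the function $W(tc)$ is invariant under multiplication of $u$ by a fixed open subgroup of the units. So large values of $|u|$ contribute zero.

In the remaining region the integral is
$$\iint\psi\big(v-u+\tfrac a{uv}\big)B(u,v)\,\frac{du\,dv}{|uv|},\qquad B(u,v)=|u^2v|\,W\big(t\,\diag(-\tfrac1{uv},v,u)w_2\big).$$
The function $B$ is invariant under a fixed open subgroup of $(F^\times)^2$. Put $\rho=\max(|u|,|v|,|a/uv|)$, and suppose that $\rho$ is large. Average over $(u,v)\mapsto(u(1+\varepsilon),v(1+\varepsilon'))$, where $|\varepsilon|,|\varepsilon'|$ are at most a small multiple of $\rho^{-1/2}$. On this range the phase is affine in $(\varepsilon,\varepsilon')$ modulo the kernel of $\psi$. So the average vanishes unless
$$|u+a/uv|\ll\rho^{1/2},\qquad|v-a/uv|\ll\rho^{1/2}.$$
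These inequalities force $|u|=|v|=\rho=|a|^{1/3}$. They also force $v\equiv-u$ and $u^3\equiv-a$, with relative error $O(\rho^{-1/2})$. The set of such $(u,v)$ has multiplicative volume $O(|a|^{-1/3})$.

If $|a|\le A$, only a fixed compact set of $(z,u)$ contributes, and (1) follows. For (2), the contribution of a fixed compact set is supported on $|a|,|y|\ll1$ and satisfies the bound. On the stationary set we have $|y|\,|a|^{1/3}\ll1$ by Lemma \ref{support}, and $|B|\ll\delta(t)^{1/2}\sigma(t)^d$. Since $\delta(t)^{1/2}=|a|^{5/2}|y|^{9/2}$, this proves (2).
\end{proof}

\subsection{The functionals $\ell_a$}
Let $\pi$ be tempered. For $a\in F^\times$, put
\begin{equation}\label{ell}
\begin{split}
\ell_a(W)&=\int_{Z_GN_H\bs H}\Lambda_{a,1}(hW)\chi(\det h)^{-1}dh\\
&=\int_{K\cap H}\int_{F^\times}\Lambda_{a,y}(kW)\,\chi(y\det k)^{-1}|y|^{-4}\,d^\times y\,dk ,
\end{split}
\end{equation}
where $\det$ is the determinant of $\GL_2$. By Lemma \ref{phase}, the integral converges absolutely and locally uniformly in $a$, and it is locally constant in $a$. Clearly $\ell_a\in\Hom_R(\pi,\chi_R)$.

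\begin{prop}\label{explicit}
We have $m(\pi)\ne0$ if and only if $\ell_a\ne0$ for some $a$.
\end{prop}

\begin{proof}
One direction is clear. For the other, let $f$ be smooth, with central character $\chi^2$ and compact support modulo $Z_G$. Put
$$W_f(g_1,g_2)=\int_Nf(g_1^{-1}ng_2)\psi_N(n)^{-1}dn.$$
Let $\bar\Lambda_{a,y}$ be defined like $\Lambda_{a,y}$, with $\xi$ inverted. We first prove

\textbf{(1)} $\displaystyle\int_{N_HU}f(v)\xi(v)^{-1}dv=\iint\delta(t(a,y))^{-1}|y|\,(\bar\Lambda_{a,y}\otimes\Lambda_{a,y})(W_f)\,da\,dy$,

\noindent where $\xi$ is extended trivially to $N_H$.

We use the usual exchange of roots. Let $C$ be a unipotent group with a character $\theta$. Let $A,B$ be root subgroups which normalize $C$ and fix $\theta$. Assume that $[A,B]\subset C$, and that $\theta$ of the commutator of elements with coordinates $\alpha,\beta$ is $\psi(\pm\kappa\alpha\beta)$, with $\kappa\ne0$. Extend $\theta$ to $CA$ and to $CB$. Fourier inversion on $B$ gives
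$$\int_{CA}f\theta^{-1}=|\kappa|\int_{A\times A}\theta(x')\theta(x)^{-1}\int_{CB}f(x'^{-1}vx)\theta(v)^{-1}dv\,dx\,dx' .$$
Start from $N_HU$, and perform the following operations. Here $ij\to kl$ means exchanging $A=x_{ij}(F)$ for $B=x_{kl}(F)$, with $\theta$ trivial on $B$.
\begin{enumerate}
\item[(a)] Exchange $51\to16$ and then $43\to35$. The resulting group is generated by the root subgroups
$$16,\ 21,\ 23,\ 24,\ 25,\ 26,\ 31,\ 35,\ 36,\ 41,\ 45,\ 46,\ 56.$$
\item[(b)] Exchange $41\to15$.
\item[(c)] Take the Fourier expansion along $x_{34}(F)$, with dual variable $y$.
\item[(d)] Exchange $31\to14$ and then $21\to13$.
\item[(e)] Take the Fourier expansion along $x_{12}(F)$, with dual variable $a$.
\end{enumerate}
The commutators in the five exchanges lie in the root subgroups $56$, $45$, $45$, $34$, $23$. So $\kappa=y$ in the fourth exchange and $\kappa=1$ in the others. We end with the group $N$ and the character $n\mapsto\psi_N(t(a,y)nt(a,y)^{-1})$. The variables $x,x'$ assemble into elements of the form \eqref{coord}. Conjugating by $t(a,y)$ gives (1). The order of integration can be changed because, by Lemma \ref{support}, $(u',r,z')$ stays in a fixed compact set, while $(z,u)$ stays in a compact set independent of $a$.

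Apply (1) to the right translates of $f$ by $H$, and use \eqref{shift}. We get
\begin{equation}\label{unfold}
\int_{Z_G\bs R}f\chi_R^{-1}=\iint\delta(t(a,y))^{-1}|y|^5\chi(y)\,(\bar\Lambda_{a,y}\otimes\ell_a)(W_f)\,da\,dy .
\end{equation}
Suppose that $W_f$ is bounded of some degree in both variables. Expand $\ell_a$ by \eqref{ell}, with variable $y'$, and apply Lemma \ref{phase}(2) twice. Up to logarithmic factors, the resulting integral is majorized by
$$\int_{F^\times}\iint_{|y|,|y'|\ll\|a\|^{-1/3}}|a|\,\|a\|^{-2/3}|y|^{3/2}|y'|^{1/2}\,d^\times y\,d^\times y'\,d^\times a\ll\int_{F^\times}|a|\,\|a\|^{-4/3}d^\times a .$$
This converges, even with the logarithmic factors, and so justifies the interchange of integrals in \eqref{unfold}.

By \cite[Lemma 2.14.1]{BP}, the map $f\mapsto W_f$ extends continuously from the weak Harish-Chandra Schwartz space to the space of smooth Whittaker functions in two variables satisfying such bounds. Compactly supported functions are dense. So \eqref{unfold} remains valid for the extended functional of Theorem \ref{wan}(3).

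If $f$ is a matrix coefficient of $\pi$, then $W_f(g_1,\cdot)$ lies in the Whittaker model of $\pi$ for every $g_1$. If all $\ell_a$ vanish on $\pi$, the right side of \eqref{unfold} is therefore zero. Theorem \ref{wan}(3) then gives $m(\pi)=0$.
\end{proof}

\section{Proof of Propositions \ref{nonzero} and \ref{key}}

\subsection{Localization}
We shall use the following principle several times. Let $\mu(W)=\int\mu_x(W)dx$ be absolutely convergent, where each $\mu_x$ transforms by a character $\theta_x$ of a fixed vector group. Suppose that $\mu=0$. Replace $W$ by its convolutions with test functions on that group. By injectivity of the Fourier transform, the integral of $\mu_x(W)$ over almost every fibre of $x\mapsto\theta_x$ is zero.

In our applications the fibre integrals are translates of one functional. The majorant \eqref{gauge} changes by a bounded factor under right translation by a compact set. So, by Fubini's theorem, these integrals all converge absolutely and vary continuously. Hence they all vanish.

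\subsection{Proof of Proposition \ref{nonzero}}
Put $\lambda_0(W)=\int_FW(x_{43}(r))dr$. Let $M_P$ be the stabilizer in $P$ of $L'=\langle e_3,e_5,e_6\rangle$. The symbol $\kappa$ denotes various characters. Suppose that $\CZ_\pi=0$. Since $f$ is arbitrary on $K\cap P\bs K\cap J$, we get
$$\int_{Z_G(N\cap M_P)\bs M_P}\lambda_0(mW)\kappa(m)dm=0\qquad\text{for all }W.$$

The functional $\lambda_0$ transforms under the abelian group $\Hom(L',L)$ by $u\mapsto\psi(u_{23}+u_{45})$. The $M_P$-orbit of this character is the set of nontrivial characters which are trivial on the unipotent radical of $P$. Its stabilizer is the semidirect product of a subgroup of $N$ with
$$M'=\{\diag(g,g,g'):g'\text{ diagonal},\ \det g'=\det g\},$$
written with respect to $V_1,V_2,V_3$. By localization, the integral over $Z_G(N\cap M')\bs M'$ vanishes.

Next, $\lambda_0$ transforms under $x_{12}(c)x_{14}(c')$ by $\psi(c)$. This character has an open $M'$-orbit, with stabilizer $Z_G(N\cap M')t(F^\times)$. Hence
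$$\iint W(t(y)x_{43}(r))\kappa(y)\,dr\,d^\times y=0 .$$
The integrand transforms under $x_{35}(c)$ by $\psi(rc)$, so $\int W(t(y))\kappa(y)d^\times y=0$. Finally, $x_{34}(c)$ acts on this integrand by $\psi(yc)$. We conclude that $W(1)=0$ for all $W$, which is absurd. \qed

\subsection{Proof of Proposition \ref{key}}
\textbf{Step 1: reduction to a Levi subgroup.} Let $Q=M_QN_Q\subset J$ be the stabilizer of the isotropic plane $V_1$. With respect to $V_1,V_2,V_3$, the group $M_Q$ consists of the elements
$$m(g,g')=\diag\big(g,\tfrac{\det g'}{\det g}\,g,\,g'\big),\qquad g,g'\in\GL_2(F).$$
Let $M^1$ be the subgroup where $\det g=\det g'$. Put
$$F_\Phi(g)=|\nu(g)|^{-3}\int_{V_1\times V_1}\Phi(g^{-1}v,g^{-1}v')\,|\det(v,v')|\,dv\,dv' .$$
This function transforms on the left by a positive character of $Q$. Every smooth function with that transformation law arises from some $\Phi$ supported on linearly independent pairs.

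The $N_0$-orbit of $V_1$ consists of the planes in $L$ which do not contain $e_1$. Its stabilizer is $N\cap Q$. Changing variables in \eqref{SW}, we find $f_\Phi(g)=\int_{(N\cap Q)\bs N_0}F_\Phi(ng)dn$. Therefore
$$\CZ_\pi(W,f_\Phi)=\int_{Z_G(N\cap Q)\bs J}W(g)F_\Phi(g)\chi(\nu(g))^{-1}dg ,$$
and this converges absolutely. Define
\begin{gather*}
\lambda_J(W)=\int_{(N\cap N_Q)\bs N_Q}W(n)dn,\\
\CL_J(W)=\int_{Z_G(N\cap M^1)\bs M^1}\lambda_J(mW)\chi(\nu(m))^{-1}dm .
\end{gather*}
A positive character of $M^1$ which is trivial on $Z_G$ is trivial. So, by the Iwasawa decomposition, $\CZ_\pi$ vanishes on $I^+$ if and only if
$$\int_{F^\times}\CL_J\big(m(1,\diag(y,1))W\big)\kappa(y)d^\times y=0\qquad\text{for all }W,$$
where $\kappa$ is a certain character. Let $\CX\subset U$ be the subgroup $Y=Z=0$. The integrand transforms under $\CX$ by $\psi(y^{-1}\tr X)$. By localization,

\textbf{(1)} $\CZ_\pi$ vanishes on $I^+$ if and only if $\CL_J=0$.

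\textbf{Step 2: change of Lagrangian.} Let $\CH$ be the unipotent radical of the stabilizer in $G$ of the flag $V_1\subset V_1\oplus V_3$. Its center is $\CX$. Modulo $\{\tr X=0\}$, it is a Heisenberg group of dimension $9$. The subgroups
$$A_0=(N\cap\CH)\CX,\qquad A_J=N_Q\CX,\qquad A=U\cap\CH$$
correspond to Lagrangians, and $A\cap A_J=\CX$. On each of them $\theta(h)=\psi(h_{23}+h_{45})$ is a character.

The functional $\lambda_0$ is $(A_0,\theta)$-equivariant. Integrating it against $\theta^{-1}$ over $(A_0\cap A_J)\bs A_J$ gives $\lambda_J$. Integrating it over $(A_0\cap A)\bs A$ gives
$$\lambda_A(W)=\int_{F^3}W(x_{21}(z)x_{41}(z')x_{43}(r))\,dz\,dz'\,dr .$$

By the Stone-von Neumann theorem, the $(\CX,\theta)$-coinvariants of $\pi$ have the form $\mathcal S\otimes\pi'$. Here $\mathcal S$ is the Heisenberg representation and $\CH$ acts trivially on $\pi'$. Each of the three subgroups has a unique equivariant functional on $\mathcal S$, up to scalars. The integrals just considered carry one of these functionals to a nonzero multiple of another. So $\lambda_0,\lambda_J,\lambda_A$ have the same component on $\pi'$, and
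$$\lambda_J(W)=c\int_{\CX\bs A_J}\lambda_A(hW)\theta(h)^{-1}dh,\qquad\lambda_A(W)=c'\int_{\CX\bs A}\lambda_J(hW)\theta(h)^{-1}dh,$$
with $c,c'\neq0$.

For any $(A,\theta)$-equivariant functional in place of $\lambda_A$, the first integrand is supported in a compact set depending only on $W$. The same holds for the second integrand. The group $M^1$ normalizes $A$ and $A_J$, and it preserves $\theta$ and the Haar measures. Hence for every $W$ there are $W_1,W_2\in\pi$ such that
$$\lambda_J(mW)=\lambda_A(mW_1),\qquad\lambda_A(mW)=\lambda_J(mW_2)\qquad(m\in M^1).$$
Define $\CL_A$ like $\CL_J$, with $\lambda_A$ in place of $\lambda_J$. It converges absolutely, and

\textbf{(2)} $\CL_J=0$ if and only if $\CL_A=0$.

\textbf{Step 3: Fourier expansion in $Y$.} The functional $\lambda_A$ is invariant under $x_{16}(F)$ and $x_{36}(F)$, and it transforms by $\psi$ under $x_{56}(F)$. Put
$$\lambda_a(W)=\iint\lambda_A(x_{31}(u)x_{51}(u')W)\psi(-au)\,du\,du'=|a|^{-4}\Lambda_{a,1}(d_a^{-1}W).$$
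The integrand is compactly supported by Lemma \ref{support}. Replacing $W$ by $x_{16}(b)W$ multiplies it by $\psi(bu')$. So Fourier inversion gives
\begin{equation}\label{inv}
\lambda_A(W)=\iint\lambda_a(x_{16}(b)W)\,db\,da .
\end{equation}

For $m=m(g,g')\in M^1$, the functional $\lambda_a\circ m$ transforms under the subgroup $X=Z=0$ of $U$ by $\psi(\tr(BY))$, where
$$B=g'^{-1}\diag(a,1)\,g,\qquad\det B=a .$$
For $\phi\in C_c^\infty(M_2(F))$, let $W_\phi$ be the convolution of $W$, along this subgroup, with the Fourier transform of $\phi$. We normalize it so that $\lambda_a(mW_\phi)=\phi(B)\lambda_a(mW)$.

Now $M^1=d_aHd_a^{-1}\ltimes\SL(V_3)$ and $N\cap M^1=d_aN_Hd_a^{-1}\cdot x_{16}(F)$. If $\phi$ is supported on invertible matrices, then \eqref{inv} gives
\begin{equation}\label{open}
\CL_A(W_\phi)=\int_{F^\times}\int_{\SL(V_3)}\phi(g'^{-1}\diag(a,1))\,|a|^{-4}\,\ell_a(d_a^{-1}g'W)\,dg'\,da .
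\end{equation}
The interchange of integrals is legitimate, because $(a,g')$ stays in a compact set and \eqref{ell} converges locally uniformly. The map $(a,g')\mapsto g'^{-1}\diag(a,1)$ is a homeomorphism onto $\GL_2(F)$. Hence $\CL_A=0$ implies that all $\ell_a$ vanish.

\textbf{Step 4: the singular matrices.} Conversely, suppose that all $\ell_a$ vanish, and fix $W$. Choose a lattice in $M_2(F)$ whose characteristic function $\phi$ satisfies $W_\phi=W$. Let $\phi_n$ be the product of $\phi$ with the characteristic function of $\{|\det B|\ge q^{-n}\}$. By \eqref{open}, $\CL_A(W_{\phi_n})=0$. By \eqref{inv},
$$\lambda_A(m(W-W_{\phi_n}))=\int_{|a|<q^{-n}}\int_F\lambda_a(x_{16}(b)mW)\,db\,da .$$
This is the mean value of $u\mapsto\lambda_A(x_{31}(u)mW)$ over the lattice dual to $\{|a|<q^{-n}\}$. That function of $u$ has compact support, so the mean value tends to $0$ for each $m$. By dominated convergence, $\CL_A(W)=0$ will follow once we show that $\sup_u|\lambda_A(x_{31}(u)mW)|$ is integrable over $Z_G(N\cap M^1)\bs M^1$.

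By the Iwasawa decomposition we may take $m=t\in T\cap M^1$. Then $\alpha_2=\alpha_4=1$ and $\alpha_1=\alpha_5$. Moving $t$ to the left in the integral defining $\lambda_A(x_{31}(u)tW)$ produces the Jacobian $|\alpha_1\alpha_3|^{-2}$, and rescales $u$. Apply Lemma \ref{support} with $u'=0$. The remaining integral vanishes unless $|\alpha_1|,|\alpha_3|\ll1$. It is bounded by a constant times
$$\delta(t)^{1/2}\sup_u\frac{(\sigma(t)+\log\|u\|)^d}{\|u\|}\int_{|z|\ll\|u\|^2}\frac{dz}{\max(\|u\|,|z|)}\ll|\alpha_1|^5|\alpha_3|^{9/2}\sigma(t)^d .$$
The modulus character of the Borel subgroup of $M^1$ is $|\alpha_1\alpha_3|^2$. So our integral is majorized by
$$\iint_{|\alpha_1|,|\alpha_3|\ll1}|\alpha_1|\,|\alpha_3|^{1/2}\sigma(t)^d\,d^\times\alpha_1\,d^\times\alpha_3<\infty .$$
We have proved

\textbf{(3)} $\CL_A=0$ if and only if $\ell_a=0$ for all $a$.

The proposition follows from (1), (2), (3) and Proposition \ref{explicit}. \qed

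\section{Proof of Proposition \ref{twist}}

\subsection{The even case}
Assume that all $n_j$ are even and that $r\geq2$. Since $\pi$ is irreducible, we may order its factors so that $\mathrm{Re}\,s_1\ge\dots\ge\mathrm{Re}\,s_r$. We filter $\pi$ by the finitely many $R$-orbits on the variety of flags of type $(n_1,\dots,n_r)$.

Every orbit contains a flag whose members have the form $B_1\oplus B_2\oplus B_3$, with $B_i\subset V_i=F^2$. Let $P'$ be the stabilizer of this flag, and put $R'=R\cap P'$. The orbit contributes
\begin{equation}\label{orbit}
\Hom_{R'}\big(\delta_{P'}^{1/2}\delta_{R'}^{-1}\otimes\textstyle\bigotimes_j\tau_j|\det|^{s_j},\ \chi_R\big),
\end{equation}
where $\delta_{R'}=|\det\mathrm{Ad}|$ on the Lie algebra of $R'$. For the open orbit, the twists restrict to the character $\prod_j|\det h|^{n_js_j/2}=1$ of $H$. So the dimension $m_0$ of \eqref{orbit} for the open orbit does not depend on the $s_j$.

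The character $\xi$ is trivial on the intersection of $U$ with the unipotent radical of $P'$ only if $B_1\subset B_2\subset B_3$ for every member of the flag. All other orbits contribute zero. Let $(v_i,v_i')$ be the ordered basis of $V_i$. Apart from the open orbit, there remain the following five. We list bases of the graded pieces of the flag. We write $p_j$ and $p_j'$ for the numbers of unprimed and primed vectors in the $j$-th piece, and we record the exponents of $|y|$ in the two modulus characters at $t(y)$.
$$\begin{array}{l|c|c|c}
\text{flag}&\delta_{P'}^{1/2}&\delta_{R'}&\frac12\sum p_jp_j'\\\hline
(v_2v_3\mid v_1v_1'v_2'v_3')&3&4&3/2\\
(v_1v_2v_3v_3'\mid v_1'v_2')&3&4&3/2\\
(v_2v_3\mid v_2'v_3'\mid v_1v_1')&2&2&1/2\\
(v_3v_3'\mid v_1v_2\mid v_1'v_2')&2&2&1/2\\
(v_2v_3\mid v_1v_3'\mid v_1'v_2')&4&4&1/2
\end{array}$$

In each case $R'$ is the semidirect product of $Z_Gt(F^\times)$ with a unipotent group. Consider a root subgroup of the Levi quotient of $P'$ which sends a primed vector to an unprimed one. It is the image of $N_H$ or of a root subgroup of $R'\cap\ker\xi$. So a functional in \eqref{orbit} factors through the Jacquet modules of the $\tau_j$ of type $(p_j,p_j')$.

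As the $\tau_j$ are tempered, the real exponents of $t(y)$ on the product of these unnormalized Jacquet modules are at least $\frac12\sum p_jp_j'$. The twists add
$$\textstyle\sum p_j\,\mathrm{Re}\,s_j=\frac12\sum(p_j-p_j')\,\mathrm{Re}\,s_j .$$
This is nonnegative by partial summation, since the partial sums of $p_j-p_j'$ are nonnegative and their total is zero. By the table, every exponent of $t(y)$ is therefore at least $1/2$. As $\chi$ is unitary, \eqref{orbit} vanishes.

\textbf{Suppose that $F$ is $p$-adic.} Coinvariants under unipotent groups are exact. On the twisted coinvariants for a non-open orbit, we have just seen that $t(\varpi)-\chi(\varpi)$ is invertible, or that these coinvariants vanish. So, by Shapiro's lemma, the non-open orbits have no homology in any degree. Hence $m(\pi)=m_0=m(\pi^0)$.

For $\GL_3(D)$, each $B_i$ is $0$ or $D$, so the condition $B_1\subset B_2\subset B_3$ leaves only the open orbit. Thus $m(\pi_D)=m(\pi^0_D)$.

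\textbf{Suppose that $F=\BR$.} The type is then $(2,2,2)$, and $m_0$ is the dimension of the space of trilinear forms on $\tau_1\otimes\tau_2\otimes\tau_3$. By Borel's lemma (see \cite{CSu}), a non-open orbit contributes the spaces \eqref{orbit} with the inducing representation tensored by symmetric powers of the conormal space.

Unipotent elements act unipotently on these powers. Every matrix entry on which $t(y)$ has weight $1$ lies in $\mathrm{Lie}(P')+\mathrm{Lie}(R)$, so the weights of $t(y)$ on the conormal space are $0$ and $1$. The exponents can thus only increase, and all these contributions vanish. Hence $m(\pi)\le m_0$.

Conversely, $m_0\ne0$ implies $m(\pi)\ne0$ by \cite[\S6.2]{Wan17}. Since $m(\pi)\le1$, the multiplicity does not depend on the twist. The same two arguments apply to $\pi_D$, where again only the open orbit matters. This proves (1).

\subsection{The odd case over a $p$-adic field}
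Absorbing imaginary parts into the $\tau_j$, we may assume that the $s_j$ are real. For $s\in\BC$, realize $\pi_s=\times_j\tau_j|\det|^{ss_j}$ on a fixed space. Then $\pi_1=\pi$, and $\pi_s$ is tempered for imaginary $s$. The family is a smooth representation over the ring $\CA$ generated by the functions $q^{\pm ss_j}$. The Jacquet integral attaches to each vector $v$ an $\CA$-valued Whittaker function $W_v$ \cite{CS}.

By Theorem \ref{wan}(1) and Proposition \ref{explicit}, there is $a$ with $\ell_a\ne0$ on $\pi_0$. By Lemma \ref{phase}(1), for imaginary $s$ we have
$$\ell_a(W_v)=\int_{F^\times}W_{hv}(t(a,y))\,\chi(y)^{-1}|y|^{-4}d^\times y ,$$
where the measure $h$ depends only on $a$ and on the level of $v$.

By the geometric lemma, the action of $t(\varpi)$ on the Jacquet module of type $(3,3)$ of the family is annihilated by a polynomial $\mathcal Q(X)=\prod(X-c_i)$, with $c_i\in\CA$. For imaginary $s$, temperedness gives $|c_i|\le q^{-9/2}$. So $e=\mathcal Q(\chi(\varpi)q^{-4})\in\CA$ does not vanish at $s=0$.

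The product $e\,\ell_a(W_v)$ is given by the integral above with $hv$ replaced by $\mathcal Q(t(\varpi))hv$. This vector maps to zero in the Jacquet module. So the integrand has compact support in $y$, uniformly in $s$.

Thus $v\mapsto e\,\ell_a(W_v)$ is an entire family of functionals, nonzero at $s=0$. It is $(R,\chi_R)$-equivariant for imaginary $s$, and hence for all $s$. Its leading Taylor coefficient at $s=1$ is a nonzero element of $\Hom_R(\pi,\chi_R)$. So $m(\pi)=1$.

\subsection{The odd case over an archimedean field}
Write $\pi=\sigma_1\times\sigma_2\times\sigma_3$, where the $\sigma_i$ are irreducible generic representations of $\GL_2(F)$ and $\sigma_3$ is a principal series. There is a nonzero form $\ell_0\in\Hom_H(\sigma_1\widehat\otimes\sigma_2\widehat\otimes\sigma_3,\chi\circ\det)$. Indeed, one can take the leading Laurent coefficient of the Rankin-Selberg integral of $\sigma_1\times\sigma_2$ against a family of principal series through $\sigma_3$ (see \cite{Jac}).

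In this paragraph we order the basis by the blocks $V_1,V_2,V_3$. Let $w$ be the block antidiagonal permutation matrix. For $\mathrm{Re}(s)\ge s_0\gg0$, the integral
$$f\mapsto\int_U\ell_0(f(wu))\xi(u)^{-1}du$$
converges. It defines a nonzero $(R,\chi_R)$-equivariant functional on
$$\pi_s=\sigma_1|\det|^s\times\sigma_2\times\sigma_3|\det|^{-s}.$$

Write each $\sigma_i$ as a quotient of a principal series. The functional then pulls back to a tempered distribution $T_s$ on $G$, which is equivariant under a Borel subgroup on the left and under $R$ on the right. Since $R$ is spherical, $T_{s_0}$ is holonomic. Moreover
$$T_s=|\Delta_2\Delta_4/\det|^{s-s_0}\,T_{s_0},$$
where $\Delta_i$ is the lower left minor of size $i$. By Bernstein's theorem (\cite{Ber}; see also \cite{GSS}), $T_s$ continues meromorphically to $\BC$.

In the compact picture, the quotient map from the principal series onto $\pi_s$ does not depend on $s$. So the continuation is a meromorphic family of continuous equivariant functionals on $\pi_s$. Its leading coefficient at $s=0$ shows that $m(\pi)\ne0$. This completes the proof of (2). \qed

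\section{Proof of Theorem \ref{gamma}}
We use the properties of the Langlands-Shahidi factors proved in \cite[Theorem 3.5]{Sha}: multiplicativity, agreement with the Artin factors at archimedean and unramified places, and the global functional equation. Both sides of the theorem behave in the same way under unramified twists of $\pi$ and $\mu$. The right side depends only on the semisimplification of the associated Weil-Deligne representation.

\subsection{Reduction to the supercuspidal case}
Suppose that $\pi$ is not supercuspidal. By multiplicativity, both sides are products of factors of the types
$$\wedge^3\phi_i\otimes\mu,\qquad\wedge^2\phi_i\otimes\phi_j\otimes\mu,\qquad\phi_i\otimes\phi_j\otimes\phi_l\otimes\mu,$$
where the $\phi_i$ are the parameters of the cuspidal support and have dimension at most $5$. Recall that $\wedge^{n-i}\phi=\wedge^i\phi^\vee\otimes\det\phi$ in dimension $n$. So each factor is of one of the following kinds.
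\begin{itemize}
\item A Rankin-Selberg factor. These are preserved by the local Langlands correspondence.
\item A twisted exterior square factor. The equality is proved in \cite{She}.
\item The factor $\wedge^2\otimes\mathrm{std}$ of $\GL_4\times\GL_2$. The equality follows from \cite{Kim03,Hen09}.
\item A triple product factor of $\GL_2$. The equality is proved in \cite{Ram}.
\end{itemize}
Hence the theorem holds for $\pi$.

For supercuspidal $\pi$ we shall construct a number field $k$ with $k_v=F$, and a cuspidal representation $\Pi$ of $\GL_6(\BA_k)$, such that:
\begin{enumerate}
\item[(a)] $\Pi_v$ is an unramified twist of $\pi$;
\item[(b)] the theorem is already known for $\Pi_w$ when $w\neq v$;
\item[(c)] for every Hecke character $\mu$, the partial $L$-function of $\wedge^3\Pi\otimes\mu$ satisfies the functional equation with the factors $\gamma(s,\wedge^3\phi_{\Pi_w}\otimes\mu_w,\psi_w)$.
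\end{enumerate}
Extend the given $\mu$ to a Hecke character. Dividing the equation in (c) by the Langlands-Shahidi functional equation then proves the theorem for $\pi$.

\begin{lem}
An irreducible six-dimensional representation of the Weil group of $F$ is induced from a quadratic extension if $p$ is odd. It is induced from a quadratic or a cubic extension if $p=2$.
\end{lem}

\begin{proof}
It is induced from a tame extension $E/F$, with an inducing representation that is irreducible on wild inertia \cite[\S1]{BH}. The dimension of the latter is a power of $p$. So $[E:F]\in\{2,6\}$ if $p$ is odd, and $[E:F]\in\{3,6\}$ if $p=2$.

It remains to see that a tame extension of degree $6$ contains a quadratic extension. This is clear if the residue degree is even. Otherwise $p$ is odd, and $E$ contains a quadratic extension $E_0(\sqrt c)$ of its maximal unramified subextension $E_0$. Since $[E_0:F]$ is odd, the map $F^\times/F^{\times2}\to E_0^\times/E_0^{\times2}$ is bijective. So we may take $c\in F$.
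\end{proof}

\subsection{The quadratic case}
Let $\phi_\pi=\Ind_{E/F}\phi_\tau$, with $E/F$ quadratic and $\tau$ a unitary supercuspidal representation of $\GL_3(E)$. Choose a quadratic extension $k_1/k$ with $k_1\otimes k_v=E$. Choose a cuspidal representation $\CT$ of $\GL_3(\BA_{k_1})$ with component $\tau$ at $v$, unramified at all other finite places (\cite[Appendice 1]{Hen84}, \cite[Proposition 5.1]{Sha}).

Let $\Pi$ be the automorphic induction of $\CT$ (\cite{AC,Hen12}). Then $\Pi_v=\pi$, so $\Pi$ is cuspidal. The other finite components are not supercuspidal. This gives (a) and (b). If $\theta$ generates the Galois group of $k_1/k$, then at every place
$$\wedge^3\Ind\,\phi=\Ind(\det\phi)\oplus\Ind(\phi^\vee\otimes\det\phi\otimes\phi^\theta).$$
So the $L$-function in (c) is the product of a Hecke $L$-function and a $\GL_3\times\GL_3$ Rankin-Selberg $L$-function over $k_1$. This gives (c). In particular, \textbf{the theorem holds whenever $p$ is odd.}

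\subsection{The cubic case}
Let $p=2$ and $\phi_\pi=\Ind_{E/F}\phi_\tau$, with $E/F$ cubic and $\tau$ a supercuspidal representation of $\GL_2(E)$. After an unramified twist, the central character of $\tau$ has finite order.

By weak approximation and Krasner's lemma, there is a totally real field $k$ having a single place $v$ above $2$, with $k_v=F$. In the same way there is a totally real non-Galois cubic extension $k_1/k$ with $k_1\otimes k_v=E$. Let $k_2$ be its Galois closure and $k'\subset k_2$ the quadratic subextension. Let $\eta$ be the quadratic character of $k'/k$.

Choose a cuspidal representation $\CT$ of $\GL_2(\BA_{k_1})$ with component $\tau$ at $v$ and central character of finite order. We require its infinite components to be discrete series of pairwise distinct even weights, all at least $4$. Such a $\CT$ exists by the limit multiplicity theorem \cite{Clo}, or by Poincar\'e series as in Lemma \ref{glob}, since we allow arbitrary ramification at odd places.

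The base change $\CT_{k_2}$ is cuspidal, because $k_2$ is totally real. Its three conjugates over $k'$ are distinct, because their weights differ. So its automorphic induction $\Pi'$ to $\GL_6(\BA_{k'})$ is cuspidal, and it is regular algebraic. Its Satake parameters are those of $\Ind_{k_1/k}\CT$ restricted to $k'$, so $\Pi'$ is invariant under the Galois group of $k'/k$. By \cite{AC}, $\Pi'$ is the base change of a cuspidal regular algebraic representation $\Pi$ of $\GL_6(\BA_k)$.

Choose an odd prime $\ell$ which splits completely in $k'$. Let $\rho_\CT$ and $\rho_\Pi$ be the $\ell$-adic Galois representations attached to $\CT$ \cite{Tay} and to $\Pi$ \cite{HLTT}. We normalize both to correspond to the twists by $|\det|^{-1/2}$. By the Chebotarev density theorem, $\rho_\Pi$ and $\Ind_{k_1/k}\rho_\CT$ have the same restriction to $k'$. This restriction is irreducible, since $\rho_\CT$ is irreducible over $k_2$ and its three conjugates are distinct. After replacing $\Pi$ by $\Pi\otimes\eta$ if necessary, we therefore have $\rho_\Pi=\Ind_{k_1/k}\rho_\CT$.

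By local-global compatibility \cite{Tay,Var}, the parameter of $\Pi_w$ and the parameter induced from $\CT_w$ have the same semisimplification at every finite $w\nmid\ell$. The remaining places split in $k'$, and there the two parameters agree by construction. Since $\phi_\pi$ is irreducible, (a) follows. Condition (b) holds because $v$ is the only place above $2$.

Finally, let $\theta\in\mathrm{Gal}(k_2/k)$ have order $3$, and let $\mathrm{As}$ denote tensor induction from $k_1$ to $k$. Decomposing the exterior cube of a sum of three planes gives, at every place,
$$\wedge^3\Ind_{k_1/k}\phi=(\mathrm{As}\,\phi\otimes\eta)\oplus\Ind_{k_2/k}\big(\phi|_{k_2}\otimes(\det\phi|_{k_2})^\theta\big).$$
The second summand gives a standard $L$-function of $\GL_2$ over $k_2$. The first gives the Asai cube $L$-function of a twist of $\CT$, because $\mu\eta$ extends to a Hecke character of $k_1$. That $L$-function satisfies the functional equation with the Artin factors by \cite{Chen} (see also \cite{HL}). This proves (c), and finishes the proof of Theorem \ref{gamma}. \qed

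\end{document}
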